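\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Cg}{\mathfrak{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\\}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The $\Cc^1$ stability conjecture for semilinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the stability conjecture of Palis and Smale for autonomous semilinear parabolic equations
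$$\dot u+Au=F(u).$$
The flow on the global attractor is structurally stable under $\Cc^1$ perturbations of $F$ if and only if it satisfies Axiom~A and the strong transversality condition. No inertial manifold is assumed. The result covers the equation $\partial_tu=\Delta u+f(x,u,\nabla u)$ in any space dimension and the two-dimensional Navier--Stokes equations. For the scalar equation, we also give a converse that uses perturbations of $f$ only, and we construct structurally stable chaotic attractors.
\end{abstract}

\section{Introduction}

Let $X$ be a real Hilbert space with scalar product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$, and let $A$ be a positive self-adjoint operator on $X$ with compact inverse. We write $X^\gamma=D(A^\gamma)$, fix $\alpha\in(0,1)$ and take $Y=X^\alpha$, with norm $\|\cdot\|$, as phase space. The $\Cc^1$ maps $F:Y\to X$ that are bounded together with their derivative form a Banach space $\Cg^1$. Its norm is $\|F\|_1$, and $\|F\|_0=\sup|F|$. Each $F\in\Cg^1$ defines a semiflow $S_F(t)$ on $Y$ through
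\begin{equation}\label{eq}
\dot u+Au=F(u).
\end{equation}
The solutions that are defined and bounded on $\RR$ form a space $\Kc_F$, which is compact for locally uniform convergence and carries the flow $u\mapsto u^t=u(\cdot+t)$. The global attractor is $\Ac_F=\{u(0)\,|\,u\in\Kc_F\}$. The unperturbed nonlinearity $F$ is always assumed to have the following two properties. They are not required of its perturbations.
\begin{itemize}
\item[(H1)] $F$ extends to a $\Cc^1$ map from $X^\beta$ to $X$, for some $\beta<\alpha$.
\item[(H2)] For $t>0$, $S_F(t)$ is injective on $\Ac_F$, and its derivative at each point of $\Ac_F$ is injective with dense range.
\end{itemize}

The model example is the scalar equation studied by Brunovsk\'y, Joly and Raugel \cite{BJR},
\begin{equation}\label{scalar}
\partial_tu=\Delta u+f(x,u,\nabla u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
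Here $\Omega\subset\RR^d$, $d\geq2$, is a bounded $\Cc^{2,\gamma}$ domain and $f\in\Cc^1_b(\overline\Omega\times\RR\times\RR^d)$. One takes $X=L^2(\Omega)$ and $1/2<\beta<\alpha$. Then (H1) follows from the embedding $X^\beta\subset W^{1,q}$ for some $q>2$, and (H2) from the backward uniqueness theorem of \cite{BT}. The boundedness of $f$ is the usual normalization: a dissipative nonlinearity is cut off far from the attractor. Reaction-diffusion systems and the two-dimensional Navier--Stokes equations fit the framework in the same way.

We call $F$ and $G$ {\bf equivalent} if there are a homeomorphism $H:\Kc_F\to\Kc_G$ and increasing homeomorphisms $\tau_u$ of $\RR$, with $\tau_u(0)=0$, such that $H(u^t)=H(u)^{\tau_u(t)}$. Under backward uniqueness, this is the usual topological equivalence of the flows on $\Ac_F$ and $\Ac_G$. We call $F$ {\bf structurally stable} if it is equivalent to every $G$ in some neighborhood of $F$ in $\Cg^1$. Axiom~A and strong transversality are defined in Section~\ref{sec-dyn}.

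\begin{theorem}\label{th-main}{\bf Characterization of structural stability}\\
Let $F\in\Cg^1$ satisfy (H1) and (H2). The following properties are equivalent.
\begin{enumerate}[i)]
\item $F$ is structurally stable.
\item $F$ satisfies Axiom A and the strong transversality condition.
\item For every $u\in\Kc_F$, the only bounded solution $\psi:\RR\to X$ of
\begin{equation}\label{adjoint}
-\dot\psi+A\psi=DF(u(t))^*\psi
\end{equation}
with $\langle\psi,\dot u\rangle\equiv0$ is $\psi=0$.
\end{enumerate}
When they hold, there is $C$ such that, for $G$ close to $F$ in $\Cg^1$, the equivalence can be chosen with $\tau_u$ of class $\Cc^1$ and
\begin{equation}\label{lip}
\|H(u)(\tau_u(t))-u(t)\|+|\tau_u'(t)-1|\leq C\|G-F\|_0\qquad\text{for all }u\in\Kc_F,\ t\in\RR.
\end{equation}
\end{theorem}

A first consequence is a reduction to a differential equation of class $\Cc^1$ in finite dimension, with no spectral gap condition. Let $P_N$ be the orthogonal projection onto the span $E_N$ of the first $N$ eigenvectors of $A$.

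\begin{coro}\label{coro-galerkin}{\bf Galerkin approximations have the exact dynamics}\\
If ii) holds, then for all large $N$ the flow on $\Ac_F$ is topologically equivalent to the flow on the global attractor of $\dot y+Ay=P_NF(y)$, $y\in E_N$.
\end{coro}

The proof of i)$\Rightarrow$ii) uses perturbations that are not local in $x$, such as Galerkin truncations. For \eqref{scalar}, one may prefer to perturb $f$ only. In that class we obtain the converse for the quantitative form \eqref{lip} of stability, but not for mere topological stability.

\begin{theorem}\label{th-scalar}{\bf Stability within the class of scalar equations}
\begin{enumerate}[1)]
\item If \eqref{scalar} satisfies Axiom A and strong transversality, then every $g$ close to $f$ in $\Cc^1_b$ is equivalent to $f$, and \eqref{lip} holds with right-hand side $C\|g-f\|_\infty$.
\item Conversely, assume that $f$ is $\Cc^\infty$, that all equilibria and periodic orbits are hyperbolic, and that the conclusion of 1) holds. Then \eqref{scalar} satisfies Axiom A and strong transversality.
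\end{enumerate}
\end{theorem}

Section~\ref{sec-scalar} gives equations \eqref{scalar} to which 1) applies and whose attractors contain horseshoes.

\bigskip
\noindent{\bf Parametrices, Galerkin systems and high frequencies.}\\
The classical proofs of stability show that the conjugacy is injective and obtain its surjectivity from the topology of the manifold. This is not available for an attractor, which is not a manifold and changes with $F$. We work with whole trajectories instead. Property iii) yields an approximate right inverse of the linearized equation with a Lipschitz kernel. Two contraction arguments then produce the equivalence and its inverse. Neither a spectral decomposition nor invariant foliations are needed, and equilibria require no separate treatment.

For the converse, the Galerkin systems of a stable equation are themselves stable. Hayashi's theorem applies to them and determines the topology of the dynamics. It remains to recover hyperbolicity for $F$ itself. The obstacle is that a solution of the linearized equation may decay arbitrarily fast by moving to high frequencies, where small perturbations cannot steer it. We avoid this by storing the recent size of the solution in one fixed eigenmode.

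\bigskip
\noindent{\bf Historical background: the stability conjecture.}\\
Palis and Smale \cite{PS} conjectured that, on a closed manifold, structural stability is equivalent to Axiom~A and strong transversality. Sufficiency was proved by Robbin \cite{Robbin} and Robinson \cite{Robinson}. Necessity in the $\Cc^1$ topology was proved by Ma\~n\'e \cite{Mane88} for diffeomorphisms and by Hayashi \cite{Hayashi} for flows, see also \cite{Wen}. For diffeomorphisms, criterion iii) is due to Ma\~n\'e \cite{Mane77}, and characterizations by Lipschitz estimates go back to Guckenheimer \cite{Guck} and Franks \cite{Franks73}.

For attractors of parabolic equations, the classical result is the stability of Morse--Smale systems, due to Oliva, see \cite{HMO}. These are generic for $f=f(x,u)$ \cite{BP} and on the circle \cite{JR}. They are not generic for \eqref{scalar}, which can be robustly chaotic \cite{Polacik}. In that setting, \cite{BJR} proves the generic transversality of orbits connecting hyperbolic equilibria and periodic orbits. This makes individual connections persistent, but it does not control the attractor as a whole. Other related results are the persistence of hyperbolic sets in Banach spaces \cite{Ruelle} and the inverse limit stability theorem of Berger and Kocsard for endomorphisms of manifolds \cite{BK}. See also Tikhomirov's recent work on structural stability and generalized hyperbolicity \cite{Tikh}. To our knowledge, neither implication between i) and ii) was known for autonomous parabolic equations beyond the Morse--Smale case.

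Several of our ingredients are adaptations. Seeking the conjugacy in the range of a right inverse, and comparing whole orbits in the uniform norm, are ideas of \cite{Robbin}. A regularization of Robbin's scheme appears in \cite{BK}. Lemma~\ref{lem-star} is modelled on Franks' lemma \cite{Franks71}, and Proposition~\ref{prop-trans} on the flattening of tangencies in \cite{Robinson73}.

\bigskip
\noindent{\bf Plan of the article.}\\
Sections~\ref{sec-basic} and~\ref{sec-dyn} contain analytic and dynamical preliminaries. The parametrix is built in Section~\ref{sec-param} and the equivalence in Section~\ref{sec-equiv}. Section~\ref{sec-nec} proves the converse and completes the proof of Theorem~\ref{th-main}. Section~\ref{sec-scalar} treats the scalar equation. The appendix states the theorems on finite-dimensional flows and linear cocycles that we use.

\section{Some basic results on the equation}\label{sec-basic}

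\subsection{Bounded solutions, the linear and the adjoint equations}

The facts in this subsection are standard, see \cite{Henry}. Let $(e_j)$ be an orthonormal basis of $X$ with $Ae_j=\lambda_je_j$ and $\lambda_j$ non-decreasing. For $\gamma,j\geq0$,
\begin{equation}\label{smoothing}
\|A^je^{-At}\|_{\Lc(X,X^\gamma)}\leq Ct^{-\gamma-j}e^{-\lambda_1t/2}.
\end{equation}
For $G\in\Cg^1$, the map $(t,a)\mapsto S_G(t)a$ is $\Cc^1$ on $(0,\infty)\times Y$. A function $u\in\Cc_b(\RR,Y)$ belongs to $\Kc_G$ if and only if $u=K_0G(u)$, where
$$K_0h(t)=\int_{-\infty}^te^{-A(t-s)}h(s)\,ds.$$
So $\Kc_G$ is bounded and equicontinuous with values in each $X^\gamma$, $\gamma<1$, in terms of $\|G\|_0$ only. By Ascoli's theorem, $\Kc_G$ is compact and lies in any given neighborhood of $\Kc_F$ when $\|G-F\|_0$ is small. By (H2), $u\mapsto u(0)$ identifies $\Kc_F$ with $\Ac_F$. For $a\in\Ac_F$, we write $u_a$ for the corresponding solution and $\dot a=\dot u_a(0)$. The vector $\dot a\in Y$ depends continuously on $a$.

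The linearized equation along $u\in\Kc_F$ is
\begin{equation}\label{lin}
\dot v+Av=DF(u(t))v,
\end{equation}
and $\dot u$ is one of its solutions. Such equations are understood in the mild sense. A solution $\psi\in L^\infty(\RR,X)$ of \eqref{adjoint} in the sense of distributions is continuous, with values in a compact subset of $X$, by \eqref{smoothing}. If $\dot v+Av=DF(u)v+h$, then
\begin{equation}\label{duality}
\langle\psi(t),v(t)\rangle-\langle\psi(s),v(s)\rangle=\int_s^t\langle\psi,h\rangle .
\end{equation}

\subsection{Changes of time}

For $\theta\in\Cc_b(\RR,\RR)$ with $\|\theta\|_\infty<1/2$, set $\tau_\theta(t)=\int_0^t(1+\theta)$ and
$$K_\theta h(t)=\int_{-\infty}^te^{-A(\tau_\theta(t)-\tau_\theta(s))}h(s)(1+\theta(s))\,ds,\qquad \Phi_G(w,\theta)=w-K_\theta G(w).$$
By a change of variables, $w\in\Cc_b(\RR,Y)$ satisfies $\Phi_G(w,\theta)=0$ if and only if $w\circ\tau_\theta^{-1}\in\Kc_G$.

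\begin{lemma}\label{lem-time}
The map $\theta\mapsto K_\theta\in\Lc(\Cc_b(\RR,X),\Cc_b(\RR,Y))$ is $\Cc^2$ with bounded derivatives. Let $K'$ be its derivative at $0$ and set
$$L_w(v,\theta)=v-K_0(DF(w)v)-K'[\theta]F(w).$$
For $u\in\Kc_F$, one has $L_u(v,\theta)=v-K_0(DF(u)v+\theta\dot u)$.
\end{lemma}
\begin{proof}
Each differentiation of the exponential in a direction $\theta$ produces a factor $-A\int_s^t\theta$, and $|\int_s^t\theta|\leq(t-s)\|\theta\|_\infty$. By \eqref{smoothing}, the differentiated kernels are bounded by $C(t-s)^{-\alpha}e^{-c(t-s)}$. This proves the first claim. Moreover
$$K'[\theta]h(t)=\int_{-\infty}^te^{-A(t-s)}\Big(\theta(s)-A\int_s^t\theta\Big)h(s)\,ds.$$
For $h=F(u)$ we have $K_0h=u$, and Fubini's theorem gives $K'[\theta]h=K_0(\theta(h-Au))=K_0(\theta\dot u)$.
\end{proof}

\section{The dynamical system on the attractor}\label{sec-dyn}

\subsection{Axiom A and strong transversality}

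A {\bf critical element} is an equilibrium or a periodic orbit. For $a\in\Ac_F$, let $E^s(a)$ (resp.\ $E^u(a)$) be the space of values $v(0)$ of the solutions of \eqref{lin} along $u_a$ that are defined for $t\geq0$ (resp.\ $t\leq0$) and tend to $0$ as $|t|\to\infty$. A compact invariant set $\Lambda\subset\Ac_F$ is {\bf hyperbolic} if $Y=E^s(a)\oplus\RR\dot a\oplus E^u(a)$ is a continuous splitting over $\Lambda$, with $E^u$ of finite dimension and with uniform exponential rates of decay.

\begin{defi}
$F$ satisfies {\bf Axiom A} if the non-wandering set of the flow on $\Ac_F$ is hyperbolic and the critical elements are dense in it. It satisfies the {\bf strong transversality condition} if
\begin{equation}\label{ST}
Y=E^s(a)+\RR\dot a+E^u(a)\qquad\text{for all }a\in\Ac_F.
\end{equation}
\end{defi}

\begin{lemma}\label{lem-ST}
Condition \eqref{ST} implies property iii) of Theorem~\ref{th-main}.
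\end{lemma}
\begin{proof}
Let $\psi$ be a bounded solution of \eqref{adjoint} orthogonal to $\dot u$. By \eqref{duality}, $\psi(t)$ is also orthogonal to $E^s(u(t))$ and to $E^u(u(t))$. Hence it is orthogonal to $Y$.
\end{proof}

\subsection{Stable and unstable manifolds}

We recall the stable manifold theorem for hyperbolic sets of semiflows, see \cite[Section 15]{Ruelle}. It identifies \eqref{ST} with the transversality of the stable and unstable manifolds through $a$.

\begin{theorem}\label{th-manifolds}
Let $\Lambda$ be an isolated hyperbolic set and $O$ a neighborhood of $\Lambda$. There are $\Cc^1$ discs $W^s_{loc}(y)$ of finite codimension, depending continuously on $y\in\Lambda$ in the $\Cc^1$ topology, with the following properties.
\begin{enumerate}[a)]
\item The positive orbit of a point of $W^s_{loc}(y)$ stays in $O$ and is asymptotic to the orbit of $y$.
\item A solution that tends to $\Lambda$ as $t\to+\infty$ lies in the interior of such a disc at all large times.
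\item The tangent space of $W^s_{loc}(y)$ at $a\in\Ac_F$ is $E^s(a)+\RR\dot a$.
\end{enumerate}
The same holds in negative time, with finite-dimensional discs $W^u_{loc}(y)$ and with $E^u$.
\end{theorem}

\section{A parametrix for the linearized equation}\label{sec-param}

In this section and the next one, we assume property iii) of Theorem~\ref{th-main}.

A {\bf kernel} from a Banach space $Z$ to a Banach space $Z'$ is an element $k$ of $L^1(\RR,\Cc^0(\Ac_F,\Lc(Z,Z')))$. Along each $u\in\Kc_F$, it defines an operator
$$k_uh(t)=\int_\RR k(t-s,u(s))h(s)\,ds$$
on bounded continuous functions, of norm at most $\int\sup_a\|k(t,a)\|\,dt$. Composition of operators corresponds to the product
$$(kk')(t,a)=\int_\RR k(t-s,u_a(s))k'(s,a)\,ds,$$
for which the norm of kernels is submultiplicative.

\begin{proposition}\label{prop-green}
There is a kernel $g$ from $X$ to $Y\times\RR$ such that $L_ug_u=K_0$ for all $u\in\Kc_F$.
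\end{proposition}
\begin{proof}
\step{First step: a density property}
For $a\in\Ac_F$ and $(v,\theta)\in\Cc_c^\infty(\RR,D(A)\times\RR)$, set
$$\Dc_a(v,\theta)=\dot v+Av-DF(u_a)v-\theta\dot u_a .$$
An element of $L^\infty(\RR,X)$ that annihilates the range of $\Dc_a$ is a bounded solution of \eqref{adjoint} orthogonal to $\dot u_a$. By iii) and the Hahn--Banach theorem, this range is dense in $L^1(\RR,X)$.

\step{Second step: an approximate fundamental solution}
Let $\varrho_a(t)=1_{t>0}DF(u_a(t))e^{-At}\in\Lc(X)$. Fix $N$ such that $\int\|\varrho_a(t)(I-P_N)\|\,dt\leq1/4$. For $j\leq N$, choose $(v_j,\theta_j)$ with $\|\Dc_a(v_j,\theta_j)-\varrho_ae_j\|_{L^1}<1/(4N)$, and put $g_a(t)z=\sum_j\langle z,e_j\rangle(v_j,\theta_j)(t)$. The inequality
$$\int_\RR\|(\Dc_bg_a-\varrho_b)(t)\|_{\Lc(X)}\,dt<\frac12$$
holds for $b=a$, hence for all $b$ in a neighborhood of $a$. Cover $\Ac_F$ by finitely many such neighborhoods, of points $a_i$, and let $(\pi_i)$ be a subordinate partition of unity. Define
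$$g^0(t,b)=(1_{t>0}e^{-At},0)+\sum_i\pi_i(b)g_{a_i}(t),\qquad r(t,b)=\sum_i\pi_i(b)(\Dc_bg_{a_i}-\varrho_b)(t).$$
Since $u(t)=u_{u(s)}(t-s)$, Lemma~\ref{lem-time} gives $L_ug^0_u=K_0(I+r_u)$.

\step{Third step: inversion of $I+r$}
We have $\int\|r(t,b)\|\,dt\leq1/2$ and $\|r(t,b)\|\leq C(1+|t|^{-\alpha})e^{-c|t|}$ for all $b$. So there is $\mu\in(0,c)$ such that $\int e^{\mu|t|}\|r(t,b)\|\,dt\leq3/4$ for all $b$. By Fubini's theorem,
$$\int_\RR e^{\mu|t|}\|r^n(t,b)\|\,dt\leq(3/4)^n .$$
Repeated convolution removes the singularity at $t=0$, so $\|r^{n_0}(t,b)\|\leq Ce^{-\mu|t|}$ for some $n_0$. Writing $r^{n_0+n}=r^{n_0}r^n$, we get $\|r^{n_0+n}(t,b)\|\leq C(3/4)^ne^{-\mu|t|}$. Hence $g=\sum_{n\geq0}g^0(-r)^n$ converges in the space of kernels, and $L_ug_u=K_0$.
\end{proof}

We now give up exactness in exchange for Lipschitz regularity.

\begin{coro}\label{coro-J}
There is a bounded family of operators $J_{w,\theta}:\Cc_b(\RR,Y)\to\Cc_b(\RR,Y\times\RR)$, indexed by $w\in\Cc_b(\RR,Y)$ and $\|\theta\|_\infty<1/2$, such that:
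\begin{enumerate}[a)]
\item $(w,\theta)\mapsto J_{w,\theta}$ is Lipschitz from the uniform norm to the operator norm;
\item the family is equivariant under translations of time, and $J_{w\circ\tau_\theta,\theta}(y\circ\tau_\theta)=(J_{w,0}y)\circ\tau_\theta$;
\item $\|L_wJ_{w,0}-I\|\leq1/4$ for all $w\in\Kc_G$, if $\|G-F\|_0$ is small enough.
\end{enumerate}
\end{coro}
\begin{proof}
For $u\in\Kc_F$, the operator $y\mapsto(y,0)+g_u(DF(u)y)$ is a right inverse of $L_u$. Approximate the kernel $g(t,a)DF(a)$ by a finite sum $k(t,a)=\sum\phi_i(t)\rho_i(a)T_i$, where $\phi_i\in\Cc_c^\infty(\RR)$, the functions $\rho_i$ are bounded and Lipschitz on $Y$, and $T_i\in\Lc(Y,Y\times\RR)$. Set
$$J_{w,\theta}y(t)=(y(t),0)+\int_\RR k\big(\tau_\theta(t)-\tau_\theta(s),w(s)\big)y(s)(1+\theta(s))\,ds.$$
Properties a) and b) are clear from this formula. If the approximation is good enough, then $\|L_uJ_{u,0}-I\|\leq1/8$ on $\Kc_F$. By dominated convergence, $(L_wJ_{w,0}y)(0)$ is continuous in $w$ for locally uniform convergence, uniformly in $\|y\|_\infty\leq1$. Since $\Kc_G$ is translation invariant and lies in a small neighborhood of $\Kc_F$, property c) follows.
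\end{proof}

\section{Construction of the topological equivalence}\label{sec-equiv}

\begin{proposition}\label{prop-suff}
Property iii) implies that $F$ is structurally stable and that \eqref{lip} holds.
\end{proposition}
\begin{proof}
All norms of functions are uniform norms. Let $C_0$ be a bound for $J$ and let $\rho>0$. We write $o(1)$ for quantities that tend to zero with $\rho+\|G-F\|_1$, uniformly in $w\in\Kc_F\cup\Kc_G$. By Lemma~\ref{lem-time} and the continuity of $DF$ at the compact set $\Ac_F$, the maps
\begin{equation}\label{strict}
z\mapsto\Phi_F((w,0)+z)-L_wz\qquad\text{and}\qquad z\mapsto\Phi_G((w,0)+z)-L_wz
\end{equation}
are $o(1)$-Lipschitz on the ball of radius $4C_0\rho$. We fix $\rho$ small and then take $\|G-F\|_1$ small compared with $\rho$.

\step{First step: definition of $H$}
Let $u\in\Kc_F$. By \eqref{strict} and Corollary~\ref{coro-J}~c), the map
$$y\mapsto y-\Phi_G((u,0)+J_{u,0}y)$$
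is $\frac12$-Lipschitz on the ball $\|y\|\leq\rho$. Its value at $0$ is $K_0(G(u)-F(u))$. So it has a unique fixed point $y$ in this ball, and $\|y\|\leq C\|G-F\|_0$. Write
$$J_{u,0}y=(v,\theta),\qquad\tau_u=\tau_\theta,\qquad H(u)=(u+v)\circ\tau_u^{-1}\in\Kc_G.$$
Then \eqref{lip} holds. By uniqueness, the fixed point associated with $u^t$ is $y^t$, so $H(u^t)=H(u)^{\tau_u(t)}$. Each Picard iterate depends continuously on $u$ for locally uniform convergence, and the iterates converge uniformly in $u$. Hence $H$ is continuous.

\step{Second step: the equation $H(u)=w$ in the time of $w$}
Fix $w\in\Kc_G$. The preimages of $w$ correspond bijectively to the pairs $(u,y)$ such that
\begin{equation}\label{pre}
u\in\Kc_F,\quad\|y\|\leq\rho,\quad u+v=w\circ\tau_\theta,\qquad\text{where }(v,\theta)=J_{u,0}y.
\end{equation}
Let $\hat y,\hat v,\hat\theta$ be the compositions of $y,v,\theta$ with $\tau_\theta^{-1}$. Then $\tau_\theta^{-1}=\tau_\vartheta$, where $\vartheta=-\hat\theta/(1+\hat\theta)$, and $u\circ\tau_\vartheta=w-\hat v$. By Corollary~\ref{coro-J}~b), the system \eqref{pre} becomes
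\begin{equation}\label{pre2}
\|\hat y\|\leq\rho,\qquad(\hat v,\hat\theta)=J_{w-\hat v,\vartheta}\,\hat y,\qquad\Phi_F(w-\hat v,\vartheta)=0,
\end{equation}
with $\|(\hat v,\hat\theta)\|\leq C_0\rho$. This transformation is reversible, by composition with $\tau_\vartheta^{-1}$.

\step{Third step: $H$ is bijective}
By Corollary~\ref{coro-J}~a), the right-hand side of the middle equation of \eqref{pre2} is $O(\rho)$-Lipschitz in $z=(\hat v,\hat\theta)$. So this equation has a unique solution $z(\hat y)$ in the ball of radius $C_0\rho$, and $z(\cdot)$ is $2C_0$-Lipschitz. The maps
$$\hat y\mapsto z(\hat y)-J_{w,0}\hat y=(J_{w-\hat v,\vartheta}-J_{w,0})\hat y\qquad\text{and}\qquad\hat y\mapsto\vartheta+\hat\theta$$
are then $O(\rho)$-Lipschitz. Together with \eqref{strict}, this shows that $\Phi_F(w-\hat v,\vartheta)+L_wJ_{w,0}\hat y$ is an $o(1)$-Lipschitz function of $\hat y$. By Corollary~\ref{coro-J}~c), the map
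$$\hat y\mapsto\hat y+\Phi_F(w-\hat v,\vartheta)$$
is $\frac12$-Lipschitz on the ball of radius $\rho$. Its value at $0$ is $K_0(G(w)-F(w))$. So \eqref{pre2} has exactly one solution. Thus $H$ is a continuous bijection between compact spaces, hence a homeomorphism.
\end{proof}

\section{Necessity of Axiom A and strong transversality}\label{sec-nec}

We now assume that $F$ is structurally stable. Let $\Uc\subset\Cg^1$ be an open ball centered at $F$, of radius at most $1$, whose elements are all equivalent to $F$.

\subsection{Finite-dimensional perturbations}

Let $R$ be larger than $\|K_0\|(\|F\|_0+1)$. We say that $G\in\Uc$ is {\bf finite} if it maps the ball of radius $R$ of $Y$ into some $E_N$. In that case, the formula $u=K_0G(u)$ shows that $\Kc_G$ is exactly the set of bounded complete solutions of
\begin{equation}\label{ode}
\dot y+Ay=P_NG(y),\qquad y\in E_N.
\end{equation}
The linearized flow induced on $Y/E_N$ is $e^{-At}$. So hyperbolicity and Morse indices of critical elements are the same for $S_G$ and for \eqref{ode}.

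Let $\chi\in\Cc_c^\infty(\RR)$ be equal to $1$ on $[0,R^2]$, and set
$$F_N(a)=F(a)+\chi(\|a\|^2)(P_N-I)F(a).$$
By (H1), $F(a)$ and $DF(a)v$ stay in a compact subset of $X$ when $a$ and $v$ are bounded in $Y$. Hence $F_N\to F$ in $\Cg^1$, and $F_N$ is a finite element of $\Uc$ for large $N$.

\begin{proposition}\label{prop-finite}
If $G\in\Uc$ is finite, then \eqref{ode} satisfies Axiom A and its non-wandering set is its chain recurrent set.
\end{proposition}
\begin{proof}
The field \eqref{ode} points inward on the boundary of a large ball of $E_N$. Extend it from this ball to a field $V$ on the sphere $S^N$ by adding one hyperbolic source. Let $V'$ be $\Cc^1$-close to $V$. In the ball, $V'$ is the field \eqref{ode} of a finite element $G+Z\circ P_N$ of $\Uc$. The chain recurrent set of $V'$ consists of the source and of the chain recurrent set of its flow on the attractor. So the flows on these chain recurrent sets are all topologically equivalent.

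By Theorem~\ref{th-fin}~a), the critical elements are dense in the chain recurrent set for some $V'$, hence for all $V'$. Thus the non-wandering set of every $V'$ is its chain recurrent set, and $V$ is $\Omega$-stable. Theorem~\ref{th-fin}~b) concludes the proof.
\end{proof}

Since $F$ is equivalent to $F_N$, the non-wandering set of the flow on $\Ac_F$ is a finite disjoint union of sets with the topological properties listed in Theorem~\ref{th-fin}~c). We call them the {\bf basic sets} of $F$. The closing property is preserved because the change of time in an equivalence is jointly continuous on compact invariant sets without equilibria. We do not yet know that the basic sets of $F$ are hyperbolic.

The next lemma turns approximate solutions into exact ones.

\begin{lemma}\label{lem-ext}
Let $\Sigma$ be a compact manifold, possibly with boundary and corners, and let $K$ be a compact subset of its interior. Let $w:\Sigma\to Y$ be a $\Cc^1$ embedding and $O$ a neighborhood of $w(K)$. Assume that $w_n\to w$ in $\Cc^1(\Sigma,Y)$ and $r_n\to0$ in $\Cc^1(\Sigma,X)$. Then there are a function $\kappa$, equal to $1$ near $w(K)$, and maps $Z_n\to0$ in $\Cg^1$, supported in $O$, such that for large $n$
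$$Z_n\circ w_n=(\kappa\circ w_n)\,r_n.$$
Moreover, $Z_n$ depends linearly on $r_n$ and takes its values in the span of $r_n(\Sigma)$.
\end{lemma}
\begin{proof}
For large $N$, the map $P_Nw$ is an embedding into $E_N$. This gives a $\Cc^1$ map $\pi$, from a neighborhood of $w(K)$ to $\Sigma$, with $\pi\circ w=\mathrm{id}$ where defined. Since $\pi\circ w_n\to\mathrm{id}$ in $\Cc^1$ near $K$, the maps $\pi_n=(\pi\circ w_n)^{-1}\circ\pi$ are defined and bounded in $\Cc^1$ on a fixed neighborhood $O'\subset O$ of $w(K)$. Take $\kappa\in\Cc^1_b(Y,\RR)$ supported in $O'$ and equal to $1$ near $w(K)$, and set $Z_n=\kappa\cdot(r_n\circ\pi_n)$.
\end{proof}

\subsection{Uniform hyperbolicity of the critical elements}

\begin{lemma}\label{lem-star}
All critical elements of $F$ are hyperbolic. Moreover, there is $\varepsilon_0>0$ with the following property. If $p$ is a periodic solution of minimal period $\omega$, and $N\geq1$, there is no Lipschitz curve $W:[0,\omega]\to E_N$ with $W(\omega)=\pm W(0)$, $W(t)\notin\RR\dot p(t)$ for all $t$, and
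\begin{equation}\label{defect}
\dist_X\big(\dot W+AW-DF(p)W,\ \RR\dot p\big)\leq\varepsilon_0\dist_Y(W,\RR\dot p)\qquad\text{a.e.}
\end{equation}
\end{lemma}
\begin{proof}
Let $D:[0,\omega]\to\Lc(Y,X)$ be bounded and measurable, with compact values and $D(t)\dot p(t)=0$. Its {\em multipliers} are the eigenvalues, on $Y/\RR\dot p(0)$, of the period map of $\dot v+Av=(DF(p)+D)v$. We claim that there is $\varepsilon_0>0$, independent of $p$, such that no multiplier has modulus one if $\|D\|_\infty\leq\varepsilon_0$.

The case $D=0$ of the claim is the hyperbolicity of $p$. Next, let $\Pi_t$ be the orthogonal projection of $Y$ onto $\dot p(t)^\perp$. Given a curve $W$ as in the statement, write $\dot W+AW-DF(p)W=r+c\dot p$ with $|r|\leq\varepsilon_0\|\Pi_tW\|$, and set $D(t)v=(\Pi_tW,v)_Y\,r/\|\Pi_tW\|^2$. Then $W-(\int_0^tc)\dot p$ solves the perturbed linear equation. So $\pm1$ is a multiplier, which the claim excludes.

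To prove the claim, suppose that $D$ has a multiplier of modulus one. Replacing $D$ by $D_\pm=D\pm\eta\Pi_t$ multiplies the multipliers by $e^{\pm\eta\omega}$. For small $\eta>0$, neither $D_+$ nor $D_-$ has a multiplier on the unit circle, they have different numbers of multipliers outside it, and $\|D_\pm\|_\infty\leq2\varepsilon_0$. By projection and mollification, approximate $D_\pm$ in measure by smooth $\omega$-periodic maps $\tilde D_\pm$, with the same bound and with ranges in some $E_{N_1}$.

Let $j:\RR/\omega\mathbb Z\to Y$ be smooth and uniformly close to $\dot p$. Near the orbit of $p$, the equation $(a-p(s),j(s))_Y=0$ defines a $\Cc^1$ function $s(a)$. Put $\nu(a)=a-p(s(a))$. Then $D\nu(p(t))$ is a projection with kernel $\RR\dot p(t)$ and norm at most $2$. Fix a cut-off function $\chi_0$ equal to $1$ near $0$, and set
$$Z_\pm(a)=\chi_0(\|\nu(a)\|^2/\delta^2)\,\tilde D_\pm(s(a))\,\nu(a).$$
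For small $\delta$, we have $\|Z_\pm\|_1\leq C\varepsilon_0$ with an absolute constant $C$. We choose $\varepsilon_0$ so that $C\varepsilon_0$ is less than half the radius of $\Uc$. Along $p$, the map $Z_\pm$ vanishes, and its derivative $\tilde D_\pm D\nu$ is close in measure to $D_\pm D\nu=D_\pm$. Period maps are norm continuous under bounded convergence in measure of the coefficients. Hence $p$ is a periodic solution for each
$$F^\mu=F+(1-\mu)Z_-+\mu Z_+,\qquad 0\leq\mu\leq1,$$
and it is hyperbolic for $\mu=0$ and $\mu=1$, with different Morse indices.

Apply Lemma~\ref{lem-ext} on the circle, with $w_N=P_Np$ and $r_N=P_N(F^\mu(p)-F^\mu(P_Np))$. For large $N$, this gives a continuous path
$$G^\mu=F_N+(1-\mu)Z_-+\mu Z_++Z_N^\mu$$
of finite elements of $\Uc$, all having $P_Np$ as a periodic solution. Its Morse indices at $\mu=0$ and $\mu=1$ are different, so it is non-hyperbolic for some $\mu$. This contradicts Proposition~\ref{prop-finite}.

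For an equilibrium $e$, the same argument applies with $D_\pm=\pm\eta I$, $\nu(a)=a-e$ and $\Sigma$ reduced to a point.
\end{proof}

\subsection{Hyperbolicity of the basic sets}

\begin{proposition}\label{prop-hyp}
Every basic set $\Lambda$ of $F$ is hyperbolic.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem-star}, we may assume that $\Lambda$ is not a critical element. Then $\dot a\neq0$ on $\Lambda$.

\step{First step: damping the direction of the flow}
Fix $N_0$ such that $P_{N_0}\dot a\neq0$ on $\Lambda$, and put $\ell_a=P_{N_0}\dot a/|P_{N_0}\dot a|^2$. Then $\langle\ell_a,\dot a\rangle=1$. By \eqref{lin}, $\ell$ has a continuous derivative $\dot\ell$ along the flow. Define
$$b_a(v)=\langle\dot\ell_a-A\ell_a+\ell_a,v\rangle+\langle\ell_a,DF(a)v\rangle,\qquad B(a)v=DF(a)v-b_a(v)\dot a.$$
By (H1), $B$ is a continuous map from $\Lambda$ to the compact operators from $Y$ to $X$. Consider, along the orbits $u$ of $\Lambda$, the equation
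\begin{equation}\label{damped}
\dot n+An=B(u(t))n.
\end{equation}
Its solutions satisfy $\frac d{dt}\langle\ell_u,n\rangle=-\langle\ell_u,n\rangle$, and $e^{-t}\dot u$ is one of them. If $n$ is a solution and $\dot c=b_u(n)$, then $n+c\dot u$ solves \eqref{lin}.

Suppose that \eqref{damped} has an exponential dichotomy over $\Lambda$. Choosing $c(+\infty)=0$ for the stable solutions orthogonal to $\ell_u$, and $c(-\infty)=0$ for the unstable ones, gives a hyperbolic splitting for \eqref{lin}. By Theorem~\ref{th-SS}, it is therefore enough to exclude a non-zero bounded solution $n$ of \eqref{damped} on $\RR$. Assume that there is one. Being bounded, it satisfies $\langle\ell_u,n\rangle=0$.

\step{Second step: reduction to finitely many modes}
Let $\varepsilon>0$. Choose $M>N_0$ such that, on $\Lambda$,
$$|Be_M|\leq\varepsilon\|e_M\|\qquad\text{and}\qquad|\langle Bv,e_M\rangle|\leq\varepsilon\|v\|\quad\text{for all }v\in Y.$$
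Set
$$\zeta(t)=2\varepsilon\int_{-\infty}^te^{-\lambda_M(t-s)}\|n(s)\|\,ds>0,\qquad\tilde w=n+\zeta e_M.$$
The $M$-th component of \eqref{damped} gives $|\langle n,e_M\rangle|\leq\zeta/2$. Hence $\|\tilde w\|\geq\|n\|$ and $\|\tilde w\|\geq\zeta\|e_M\|/2$. It follows that
$$|\dot{\tilde w}+A\tilde w-B\tilde w|=\big|2\varepsilon\|n\|e_M-\zeta Be_M\big|\leq4\varepsilon\|\tilde w\|.$$
By parabolic smoothing, $\|(I-P_N)n(t)\|\leq\delta_N\|n(s)\|$ for $s\in[t-2,t-1]$, where $\delta_N\to0$. Integrating in $s$, we obtain $\|(I-P_N)\tilde w\|\leq C(M,\varepsilon)\delta_N\|\tilde w\|$ at all times, for $N\geq M$. Fix $N$ so large that $\|(I-P_N)B\|\leq\varepsilon$ on $\Lambda$ and that $w=P_N\tilde w$ satisfies
\begin{equation}\label{ineq}
w\neq0,\qquad\langle\ell_u,w\rangle=0,\qquad|\dot w+Aw-P_NB(u)w|\leq5\varepsilon\|w\|.
\end{equation}

\step{Third step: closed chains with small growth}
Let $\Dc$ be the set of $D\in L^\infty(\RR,\Lc(E_N))$ such that $|D(t)v|\leq5\varepsilon\|v\|$, with the weak-$*$ topology. It is compact and metrizable, and the translation flow on $\Dc$ is topologically mixing. So the product flow on $\Lambda\times\Dc$ is transitive. Let $Q_a$ be the $X$-orthogonal projection onto $E_N\cap\ell_a^\perp$. The equations
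$$\dot w+Aw=P_NB(u)w+Q_uD(t)w$$
define a continuous linear flow on the bundle over $\Lambda\times\Dc$ with fibers $E_N\cap\ell_a^\perp$. All their non-zero solutions in this bundle satisfy \eqref{ineq}. The function $w$ of the second step is one of them. Indeed, its defect in \eqref{ineq} is orthogonal to $\ell_u$, and we can take $D(t)$ of rank one.

Decompose the bundle by Theorem~\ref{th-selgrade}. Replacing $w$ by one of its non-zero components, we obtain a bounded solution $w$ in an invariant subbundle $\mathcal V$ whose projectivization $\mathbb P\mathcal V$ is chain transitive. There are arbitrarily long intervals $[s_1,s_2]$ with $|\log(\|w(s_2)\|/\|w(s_1)\|)|\leq1$. This follows from the intermediate value theorem if $w$ tends to zero at both ends, and from the existence of a positive limit point of $\|w\|$ otherwise.

The {\em gain} of a chain in $\mathbb P\mathcal V$ is the sum of the logarithmic growths of the norm over its pieces. Fix a periodic orbit $\gamma\subset\Lambda$ and a point $z\in\Lambda\setminus\gamma$, and let $\delta>0$. Any two points of $\mathbb P\mathcal V$ are joined by a $\delta$-chain of uniformly bounded duration, hence of bounded gain. Closing up a long interval $[s_1,s_2]$, we get a closed $\delta$-chain $\Gamma_0$, of some duration $\Theta\geq1$, which passes over $z$ and has gain at most $\varepsilon\Theta/4$ in absolute value.

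Let $\Gamma_1$ be a closed $\delta$-chain with the same initial point, containing a true orbit segment of duration $10\Theta$ over $\gamma$. Let $\Gamma$ consist of $m$ copies of $\Gamma_0$ followed by $\Gamma_1$. For large $m$, the chain $\Gamma_1$ takes less than a tenth of the duration of $\Gamma$, and the absolute gain of $\Gamma$ is at most $\varepsilon/2$ times this duration.

\step{Fourth step: closing the chain}
Denote the pieces of $\Gamma$ by $(u_i,w_i)$, $0\leq i<q$, and their durations by $T_i\in[1,2]$. Scale the $w_i$ successively, with suitable signs, so that $w_{i+1}(0)$ has the same norm as $w_i(T_i)$ and an $O(\delta)$-close direction. This ends with $w_q=cw_0$, where $\log|c|$ is the gain of $\Gamma$.

Below, $N$ is fixed and $o(1)$ refers to $\delta\to0$. The closing property gives a periodic solution $p$ in $\Lambda$ and times $0=t_0<\dots<t_q$ such that $t_q$ is a period and, uniformly in $i$,
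$$t_{i+1}-t_i=T_i+o(1),\qquad p(t_i+t)=u_i(t)+o(1)\quad\text{for }0\leq t\leq3.$$
The period $t_q$ is minimal. Indeed, while following $\Gamma_1$, the solution $p$ stays close to $\gamma$ during an interval of length $5\Theta$. While following the copies of $\Gamma_0$, it comes close to $z$ in every interval of length $2\Theta$. If $t_q$ were not minimal, $p$ would have a period in $[t_q/3,2t_q/3]$. This period would translate the first interval into the part that follows $\Gamma_0$, which is impossible.

On $[t_i,t_{i+1}]$, define
$$W(t)=|c|^{-t/t_q}\Big(w_i(t-t_i)+\frac{t-t_i}{t_{i+1}-t_i}\big(w_{i+1}(0)-w_i(t_{i+1}-t_i)\big)\Big).$$
Then $W$ is Lipschitz and $W(t_q)=\pm W(0)$. Since $N$ is fixed, the correction term and its derivative are $o(1)\|w_i\|$. Using \eqref{ineq}, $\|(I-P_N)B\|\leq\varepsilon$ and $|\log|c||\leq\varepsilon t_q$, we get
$$|\dot W+AW-B(p)W|\leq(C\varepsilon+o(1))\|W\|,\qquad\langle\ell_p,W\rangle=o(1)\|W\|,$$
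with $C$ independent of $\varepsilon$ and $N$. The second relation implies $\dist_Y(W,\RR\dot p)\geq c_0\|W\|$, where $c_0>0$ depends on $\Lambda$ and $\ell$ only. Finally, $B(p)W-DF(p)W\in\RR\dot p$. Choosing first $\varepsilon$ and then $\delta$ small, we obtain \eqref{defect}, in contradiction with Lemma~\ref{lem-star}.
\end{proof}

\subsection{Strong transversality}

\begin{proposition}\label{prop-trans}
$F$ satisfies the strong transversality condition.
\end{proposition}
\begin{proof}
Assume that \eqref{ST} fails at $a$, and let $u=u_a$. By Proposition~\ref{prop-hyp}, $a$ belongs to no basic set. The solution $u$ tends to basic sets $\Lambda_\pm$ as $t\to\pm\infty$. Choose a neighborhood $O$ of $u([1,2])$ and a neighborhood $O'$ of $\Lambda_+\cup\Lambda_-$ such that $O$ is at positive distance from $O'$ and from $u(\RR\setminus(\frac12,\frac52))$. By Theorem~\ref{th-manifolds}, applied with $O'$, there are $T>3$ and $y_\pm\in\Lambda_\pm$ with $u(T)\in W^s_{loc}(y_+)$ and $u(-T)\in W^u_{loc}(y_-)$. Let $m$ be the codimension of the first disc and $k+1$ the dimension of the second.

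\step{First step: flattening the tangency}
Take a $k$-disc in $W^u_{loc}(y_-)$ through $u(-T)$, transverse to the flow, and apply $S_F(T)$. By (H2), this gives an embedding $\iota$ of a small closed ball $\mathbb B\subset\RR^k$, with $\iota(0)=a$. Likewise, composing a local equation of $W^s_{loc}(y_+)$ with $S_F(T)$ gives a submersion $\phi$ from a neighborhood of $a$ to $\RR^m$. Since \eqref{ST} fails, $D(\phi\circ\iota)(0)$ is not surjective. So its kernel $\Xi$ satisfies $\dim\Xi>k-m$.

Approximate $y_\pm$ by points of critical elements $\gamma_n^\pm\subset\Lambda_\pm$. The same construction gives maps $\iota_n\to\iota$ and $\phi_n\to\phi$ in $\Cc^1$, such that $\iota_n(\mathbb B)\subset W^u(\gamma_n^-)$ and $\phi_n^{-1}(0)\subset W^s(\gamma_n^+)$.

Let $Q$ be a right inverse of $D\phi(a)$. For small $\xi\in\Xi$, the implicit function theorem gives $c_n(\xi)\in\RR^m$ with $\phi_n(\iota(\xi)+Qc_n(\xi))=0$. Moreover $c_n\to c$ in $\Cc^1$, where $c(0)=0$ and $Dc(0)=0$. Let $\pi_\Xi$ be the orthogonal projection onto $\Xi$, and set
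$$\iota_n'(\xi)=\iota(\xi)+\chi_0(|\xi|^2/\delta_n^2)\,Qc_n(\pi_\Xi\xi).$$
If $\delta_n\to0$ slowly enough, then $\iota_n'\to\iota$ in $\Cc^1$. Also, $\phi_n\circ\iota_n'$ vanishes on a neighborhood of $0$ in $\Xi$.

\step{Second step: realization by a perturbation}
Let $\sigma$ be smooth, with $\sigma(t)=0$ for $t\leq1$ and $\sigma(t)=1$ for $t\geq2$. On $\Sigma=[\frac12,\frac52]\times\mathbb B$, put
$$v_n=S_F(t)\iota_n(\xi),\qquad v_n'=S_F(t)\iota_n'(\xi),\qquad w_n=(1-\sigma)v_n+\sigma v_n'.$$
These maps converge in $\Cc^1$ to $S_F(t)\iota(\xi)$, which is an embedding by (H2) if $\mathbb B$ is small. The defect
$$r_n=\partial_tw_n+Aw_n-F(w_n)=\sigma'(t)(v_n'-v_n)+(1-\sigma)F(v_n)+\sigma F(v_n')-F(w_n)$$
vanishes for $t\notin[1,2]$ and tends to $0$ in $\Cc^1(\Sigma,X)$. Apply Lemma~\ref{lem-ext} with $K=[1,2]\times\{0\}$, and fix a large $n$ with $G=F+Z_n\in\Uc$.

For small $\xi\in\Xi$, the curve $w_n(\cdot,\xi)$ solves the equation with nonlinearity $G$. Its continuations by $S_F$ to $t\leq\frac12$ and to $t\geq\frac52$ avoid $O$, because they stay close to $u$ for $|t|\leq T$ and stay in $O'$ afterwards. They converge to $\gamma_n^-$ and to $\gamma_n^+$. Including translations of time, the connections from $\gamma_n^-$ to $\gamma_n^+$ therefore contain a disc in $\Kc_G$ of dimension $1+\dim\Xi>k+1-m$.

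\step{Third step: comparison with a Kupka--Smale system}
By Theorem~\ref{th-fin}~a), some finite $G_*\in\Uc$ is Kupka--Smale. An equivalence between $G$ and $G_*$ maps $\gamma_n^\pm$ to critical elements $\gamma_*^\pm$ of the same kind. It preserves unstable sets and their topological dimensions, hence the Morse indices. So $W^u(\gamma_*^-)\cap W^s(\gamma_*^+)$ is empty or is a countable union of compact discs of dimension $k+1-m$. It cannot contain a disc of larger dimension, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th-main}}

Lemma~\ref{lem-ST} gives ii)$\Rightarrow$iii). Proposition~\ref{prop-suff} gives iii)$\Rightarrow$i) and \eqref{lip}. If i) holds, the non-wandering set is the union of the basic sets, in which the critical elements are dense. Propositions~\ref{prop-hyp} and~\ref{prop-trans} then give ii). Corollary~\ref{coro-galerkin} follows from the convergence $F_N\to F$ in $\Cg^1$.\hfill$\square$

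\section{The scalar equation and further questions}\label{sec-scalar}

\noindent{\bf Proof of Theorem~\ref{th-scalar}}\\
The map $f\mapsto F$ is linear and bounded, both for the $\Cc^1$ norms and for the uniform norms. So 1) follows from Theorem~\ref{th-main}.

For 2), we check property iii). It holds along hyperbolic critical elements. Let $u\in\Kc_F$ be neither constant nor periodic, and let $\psi$ be a bounded solution of \eqref{adjoint} orthogonal to $\dot u$. Take a smooth compactly supported $h$ with $\|h\|_\infty\leq1$, and write $h[u]=h(\cdot,u,\nabla u)$. The assumption, applied to $g=f+\varepsilon h$, gives $(v,\theta)$ of norm at most $C\varepsilon$ with $\Phi_G(u+v,\theta)=0$. Thus $L_u(v,\theta)=\varepsilon K_0h[u]+o(\varepsilon)$ as $\varepsilon\to0$. The function $v_1=K_0(DF(u)v+\theta\dot u+\varepsilon h[u])$ equals $v+o(\varepsilon)$ and solves
$$\dot v_1+Av_1=DF(u)v_1+\theta\dot u+\varepsilon h[u]+o(\varepsilon).$$
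Apply \eqref{duality}, divide by $\varepsilon$ and let $\varepsilon\to0$. This gives, with $C$ independent of $h$, $s_1$ and $s_2$,
\begin{equation}\label{test}
\int_{s_1}^{s_2}\!\!\int_\Omega\psi\,h(x,u,\nabla u)\,dx\,dt\leq C\big(\|\psi(s_1)\|_{L^2}+\|\psi(s_2)\|_{L^2}\big).
\end{equation}

We now use the singular nodal set theorem \cite[Theorem 4.1]{BJR}, for the differences $u(x,t)-u(x,t+s)$ with $s\neq0$. It states that the triples $(x,t,s)$ at which this difference and its spatial gradient both vanish lie in a countable union of $d$-dimensional $\Cc^1$ manifolds. Their projection to $\Omega\times\RR$ has measure zero. So $(x,t)\mapsto(x,u,\nabla u)$ is injective outside a null set, and it preserves the total variation of the measure $\psi\,dx\,dt$. Taking the supremum over $h$ in \eqref{test} yields
$$\int_{s_1}^{s_2}\|\psi(t)\|_{L^1}\,dt\leq C\big(\|\psi(s_1)\|_{L^2}+\|\psi(s_2)\|_{L^2}\big).$$
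In particular $\|\psi(t)\|_{L^1}$ is integrable on $\RR$, so it tends to zero along sequences $s_1\to-\infty$ and $s_2\to+\infty$. So does $\|\psi(t)\|_{L^2}$, because $\psi(\RR)$ is relatively compact in $L^2$. The last inequality then forces $\psi=0$.\hfill$\square$

\bigskip
\noindent{\bf Structurally stable chaotic attractors}\\
The following construction combines Theorem~\ref{th-main} with Pol\'a\v cik's realization method, see \cite{Polacik}.

\begin{proposition}
Let $\Omega$ be the unit ball of $\RR^d$. Let $V\in\Cc^\infty_b(\RR^d,\RR^d)$ satisfy Axiom~A and strong transversality, with $V(\xi)\cdot\xi<0$ for $|\xi|\geq1$. There is a smooth $f$ such that \eqref{scalar} is structurally stable and its attractor contains a topologically equivalent copy of the attractor of $V$. For $d\geq3$, it may therefore contain horseshoes.
\end{proposition}
\begin{proof}
The second Dirichlet eigenvalue $\lambda$ has orthonormal eigenfunctions $\varphi=(\varphi_1,\dots,\varphi_d)$. The matrix $M(x):\xi\mapsto\nabla(\xi\cdot\varphi)(x)$ is invertible near $x=0$. Choose smooth functions $\chi_i$, supported there, with $\int\chi_i\varphi_j=\delta_{ij}$, and let $h(x,p)=\sum_i\chi_i(x)V_i(M(x)^{-1}p)$. Fix $\rho>\max|\varphi|$. Let $q\in\Cc^\infty_b(\RR)$ be odd, with $q(u)=\lambda u$ on $[0,\rho]$ and $(q(u)/u)'<0$ for $u>\rho$. We take $f=q(u)+\varepsilon h(x,\nabla u)$.

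For $\varepsilon=0$, the equation is gradient. If an equilibrium $e$ changes sign, then $0$ is a non-principal eigenvalue of $-\Delta-q(e)/e$. Since $q(e)/e\leq\lambda$, this forces $q(e)=\lambda e$. So $e$ belongs to the set $K=\{\xi\cdot\varphi\,|\,\|\xi\cdot\varphi\|_\infty\leq\rho\}$. The non-zero equilibria of constant sign are hyperbolic sinks, because $q'(e)\leq q(e)/e$, with strict inequality somewhere. These sinks and $K$ form an attractor-repeller pair. Hence, for small $\varepsilon>0$, each bounded complete solution either converges to a sink, in which case $E^s=Y$, or stays $\Cc^1$-close to $K$ for all time.

In the second case, $\xi=\int u\varphi$ satisfies
$$\frac12\frac d{dt}|\xi|^2=\int_\Omega(q(u)-\lambda u)\,\xi\cdot\varphi\,dx+\varepsilon(V(\xi)\cdot\xi+o(1)).$$
The integral is non-positive, since $u$ and $\xi\cdot\varphi$ have the same sign where $|u|>\rho$. So $|\xi|<1$, and then $|u|<\rho$. These solutions therefore lie on the normally hyperbolic center manifold of $\partial_tu=\Delta u+\lambda u+\varepsilon h$. The vector field on it is $\varepsilon V_\varepsilon$, with $V_\varepsilon\to V$ in $\Cc^1$. For small $\varepsilon$, the field $V_\varepsilon$ on the unit ball is equivalent to $V$ and strongly transverse. The normal directions lie in $E^s+E^u$. So \eqref{ST} holds on the whole attractor, and Lemma~\ref{lem-ST} and Theorem~\ref{th-main} apply.
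\end{proof}

\noindent{\bf Some open problems}\\
We do not know whether topological stability under perturbations of $f$ alone, without the estimate \eqref{lip}, implies Axiom~A. The Galerkin reduction is not available in that class, and a closing lemma for local nonlinearities seems to be needed. Damped wave equations are also left open, because Lemma~\ref{lem-time} uses the analyticity of the semigroup.

\appendix
\section{Appendix: finite-dimensional flows and linear cocycles}

A {\bf $\delta$-chain} of a flow is a finite sequence of orbit segments of durations $T_i\in[1,2]$, each starting within $\delta$ of the end of the previous one. It is {\bf closed} if this holds cyclically. A flow on a compact metric space is {\bf chain transitive} if any two points are joined by a $\delta$-chain, for every $\delta>0$. A vector field is {\bf $\Omega$-stable} if its flow on the non-wandering set is topologically equivalent to that of every $\Cc^1$-close field.

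\begin{theorem}\label{th-fin}
Consider $\Cc^1$ vector fields on a closed manifold.
\begin{enumerate}[a)]
\item A generic field is Kupka--Smale: its critical elements are hyperbolic and their stable and unstable manifolds are transverse \cite{PdM}. Its critical elements are also dense in its chain recurrent set (Bonatti--Crovisier \cite{BC}; see \cite{GY} for vector fields).
\item An $\Omega$-stable field satisfies Axiom A (Hayashi \cite{Hayashi}).
\item The non-wandering set of an Axiom A field is a finite disjoint union of compact isolated transitive sets. Each is an equilibrium, or has no equilibrium, has dense periodic orbits and has the following closing property \cite{Bowen}. For every $\eta>0$ there is $\delta>0$ such that, for each closed $\delta$-chain with initial points $a_0,\dots,a_{q-1}$, there are a periodic solution $p$ in the set and times $0=t_0<\dots<t_q$, with $t_q$ a period of $p$, such that
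$$\dist(p(t_i),a_i)\leq\eta\qquad\text{and}\qquad|t_{i+1}-t_i-T_i|\leq\eta.$$
\end{enumerate}
\end{theorem}

\begin{theorem}[Selgrade \cite{Selgrade}, see also {\cite[Chapter 5]{CK}}]\label{th-selgrade}
Consider a continuous linear flow on a real vector bundle of finite rank over a compact chain transitive base. Then the bundle is a direct sum of continuous invariant subbundles whose projectivizations are chain transitive.
\end{theorem}

\begin{theorem}[Sacker--Sell \cite{SS}]\label{th-SS}
Let $\Lambda$ be a compact chain transitive flow and let $B:\Lambda\to\Lc(Y,X)$ be continuous. Assume that, along each orbit $u$ of $\Lambda$, the equation $\dot n+An=B(u(t))n$ has no non-zero bounded solution on $\RR$. Then these equations have an exponential dichotomy over $\Lambda$, with continuous projections and a finite-dimensional unstable bundle.
\end{theorem}

\end{document}
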